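\documentclass[a4paper,10pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Alg}{\mathrm{Alg}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\Inc}{\mathrm{Inc}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Spec}{\mathop{\rm Spec}\nolimits}
\newcommand{\hgt}{\mathop{\rm ht}\nolimits}
\newcommand{\pP}{\mathcal{P}}
\newcommand{\aA}{\mathcal{A}}
\newcommand{\bB}{\mathcal{B}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fsl}{\mathfrak{sl}}
\numberwithin{equation}{section}

\title{An optimal Murphy's law for finite dimensional algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

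\begin{document}
\maketitle

\begin{abstract}
Murphy's law asserts that a moduli space exhibits every singularity defined over $\Z$, but does not say how early a given singularity appears. We show that a singularity cut out by $L$ elementary equations appears on the scheme of associative algebras of dimension $L^{2/5+o(1)}$, and that the exponent $2/5$ cannot be lowered. The same holds for Lie algebras away from finitely many primes.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}
Two pointed schemes have the same singularity type if they are joined by a chain of smooth morphisms. Building on the universality theorem of Mn\"ev \cite{Mn, La}, Vakil \cite{Va} proved that every singularity type of finite type over $\Z$ appears on many classical moduli spaces, and called this property Murphy's law. Kapovich--Millson \cite{KM} obtained a related theorem for representation schemes of groups, and Jelisiejew \cite{Je} proved the law up to retraction for Hilbert schemes of points.

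These theorems allow the object being deformed to be as large as one likes. They leave open the quantitative problem: how bad can the deformation space of an object of \emph{given} size be? The constructions we know of add a new point or generator for every equation, so their objects are at least as large as the system of equations they encode. In this paper, we solve the quantitative problem for associative and Lie algebras, up to a factor $L^{o(1)}$. The smallest algebras turn out to be much smaller than the system.

\subsection{Schemes of algebras}
Let $\Alg_n$ (resp.\ $\Lie_n$) be the affine scheme over $\Z$ of associative multiplications (resp.\ Lie brackets) on $\Z^n$. The geometry of $\Alg_n$ was studied by Gabriel \cite{Ga} and Mazzola \cite{Maz}, and both schemes have dimension of order $n^3$ by Neretin \cite{Ne}. For the number of components of $\Alg_n$ over $\C$, the survey \cite{Mak} records the bounds $\exp(n)$ and $\exp(n^4)$, and B\'ezout's theorem gives the upper bound $2^{n^3}$.

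We measure the complexity of a scheme as follows. A \emph{system of length $L$} is a list $\Sigma$ of $L$ equations
\begin{equation}\label{elementary}
y=ab+c,
\end{equation}
in which each of $y,a,b,c$ is a variable, $0$ or $1$. Let $\Sol_m(\Sigma)$ be the scheme over $\Z$ of its solutions in $m\times m$ matrices. Every affine scheme of finite type over $\Z$ has the form $\Sol_1(\Sigma)$. If its equations can be evaluated from the variables, $0$ and $1$ by $L$ ring operations, then $\Sigma$ can be taken of length $O(L)$.

We write $S\preceq X$ if there is a smooth morphism $G\times S\to X$, where $G$ is a product of group schemes $\GL_k$ and $\PGL_k$. This relation is transitive, and it implies that every singularity of $S$ appears on $X$.

\subsection{Our result}
\begin{thm}\emph{(Theorems \ref{thm ass}, \ref{thm Lie})}\label{intro main}
There are absolute constants $C$ and $p_0$ with the following properties. Let $\Sigma$ be a system of length $L\geqslant2$, and put $n_L=L^{2/5}\exp(C\sqrt{\log L})$.
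\begin{enumerate}
\item $\Sol_1(\Sigma)\preceq\Alg_n$ for every $n\geqslant n_L$.
\item After inverting the primes $\leqslant p_0$, we have $\Sol_1(\Sigma)\preceq\Lie_n$ for some $n\leqslant n_L$.
\end{enumerate}
\end{thm}
The algebras in (1) are unital. The exponent is optimal, already for fat points over $\C$.
\begin{thm}\emph{(Theorem \ref{thm optimal})}
There is $c>0$ such that, for all large $L$, some system of length at most $L$ defines a fat point over $\C$ whose singularity type appears on neither $\Alg_n\otimes\C$ nor $\Lie_n\otimes\C$ for $n\leqslant cL^{2/5}(\log L)^{-4/5}$.
\end{thm}

The proof of Theorem \ref{intro main} has three steps.

First, we compress $L$ scalar equations into $L^{1/5+o(1)}$ equations in matrices of size $L^{2/5+o(1)}$ (Proposition \ref{compress}). Entrywise multiplication is extracted from matrix multiplication by means of Behrend's progression-free sets \cite{Be}, in the manner of Ruzsa--Szemer\'edi \cite{RS} and Coppersmith--Winograd \cite{CW}. Repeated variables are identified by a permutation, a device used in \cite{GWC}, and the permutation is carried out by a Bene\v{s} network \cite{Ben}.

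Second, we turn matrix equations into incidences by the von Staudt construction over a matrix ring (cf.\ \cite{KPY}), and realize the incidences in one algebra (Propositions \ref{staudt}, \ref{realize}). All the matrices act on the same few summands of this algebra, which is why its dimension stays small.

Third, we pass from an associative algebra $A$ to $\fsl_5(A)$, using the coordinatization of root graded Lie algebras \cite{BM} and a theorem of Kassel--Loday \cite{KL}.

For optimality, we show that the equations of $\Alg_n$ and $\Lie_n$ can be replaced by linear ones once $O(n^{5/2}\log n)$ parameters are fixed (Proposition \ref{count}). The idea of fixing a few products in order to constrain the others goes back to Sims \cite{Si}; see also \cite{Ne}.

\subsection{Applications}
The multiplicity of an irreducible component is the length of the local ring at its generic point. An algebra in characteristic $p$ is \emph{non-liftable} if its point does not lie in the closure of the characteristic zero fibre. For earlier examples of obstructions to lifting, see \cite{BP, Je}.

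\begin{cor}\emph{(Section \ref{applications})}\label{intro cor}
The following hold for associative algebras and for Lie algebras.
\begin{enumerate}
\item Let $n(e)$ be the least dimension in which the scheme of complex algebras has a component of multiplicity $e$. Then $n(e)\leqslant(\log e)^{2/5+o(1)}$.
\item Let $\lambda(p)$ be the least dimension of a non-liftable algebra in characteristic $p$. Then $\lambda(p)\leqslant(\log p)^{2/5+o(1)}$.
\item Fix $0<\varepsilon<2/5$. For large $x$, at most $\exp((\log x)^{1-\varepsilon})$ integers $2\leqslant e\leqslant x$ satisfy $n(e)\leqslant(\log e)^{2/5-\varepsilon}$. The same holds for primes $p\leqslant x$ and $\lambda(p)$.
\end{enumerate}
\end{cor}
Our construction uses non-commutativity in an essential way, and we prove nothing here about commutative algebras or Hilbert schemes of points.

\subsection{Notation and convention}
Schemes are of finite type over $\Z$ unless stated otherwise, and all implied constants are absolute. We test smoothness of a morphism on \emph{small extensions}: surjections $R\to\bar R=R/J$ of Artinian local rings, with $J$ killed by the maximal ideal.

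\section{Definitions and heuristics}

\subsection{Directed algebras}
A \emph{directed datum} is a finite totally ordered set $I$ together with a free $\Z$-module of finite rank
\[
V=\bigoplus_{i\leqslant j}V_{ij},\qquad V_{ii}=\Z e_i .
\]
Put $n=\mathrm{rk}\,V$ and identify $V$ with $\Z^n$. Let $\pP\subset\Alg_n$ be the closed subscheme on which $e_ix=\delta_{ij}x$ and $xe_i=\delta_{ki}x$ for all $x\in V_{jk}$. A point of $\pP$ is a collection of bilinear maps $V_{ij}\times V_{jk}\to V_{ik}$ for $i<j<k$, subject to associativity for each chain $i<j<k<l$. The following fact is standard (cf.\ \cite{Ga}).

\begin{lem}\label{idempotents}
The action map $\GL_n\times\pP\to\Alg_n$ is smooth.
\end{lem}
\begin{proof}
Let $R\to\bar R$ be a small extension, and let $A$ be an associative structure on $V_R$ whose reduction lies in $\pP(\bar R)$. It suffices to find a basis, congruent to the given one modulo $J$, in which $A$ lies in $\pP(R)$.

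Since $JA$ is nilpotent, the $e_i$ lift to orthogonal idempotents $\tilde e_i\in A$. Left and right multiplication by $\sum\tilde e_i$ are idempotent operators congruent to the identity, so they are the identity. Hence $A=\bigoplus\tilde e_iA\tilde e_j$. Each summand is free and reduces to $V_{ij}\otimes\bar R$, which is zero for $i>j$. Lift the given bases to these summands, taking $\tilde e_i$ when $i=j$.
\end{proof}

\subsection{Heuristic count}
This subsection only explains the exponent and is not used in the proofs. An equation in $m\times m$ matrices consists of $m^2$ scalar equations, so $\ell$ matrix equations should be able to encode about $\ell m^2$ scalar ones. An algebra that records $\ell$ such matrices needs $O(m)$ dimensions for the spaces on which they act, and $O(\ell^2)$ dimensions for their pairwise products. In dimension $n$ we can therefore afford $m\approx n$ and $\ell\approx n^{1/2}$, which gives $L\approx n^{5/2}$.

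\section{Matrix equations}
In this section, we compress scalar systems into matrix systems. Fix $r\geqslant2$ and put
\[
q=2^r+1,\qquad \Theta=(\Z/q)^r,\qquad m=q^r .
\]
We index rows and columns of $m\times m$ matrices by $\Theta$, so that $M_m=M_q^{\otimes r}$. Let $E^{(i)}_{uv}$ be the matrix units of the $i$-th factor.

A \emph{program} is a sequence of additions, subtractions and multiplications of matrices over an arbitrary commutative ring, starting from the inputs, $0$, $1$ and the $E^{(i)}_{uv}$. Each step is an equation of the form (\ref{elementary}) which uniquely determines one new variable.

\subsection{Entrywise products}
\begin{lem}\label{hadamard}
The entrywise product $F\odot F'$ is computed by a program of length $2^{O(r)}$.
\end{lem}
\begin{proof}
Let $(u,v)\mapsto(u',v')$ be a bijection of $(\Z/q)^2$. The map
\[
F\longmapsto\sum_{u,v}E^{(i)}_{u'u}\,F\,E^{(i)}_{vv'}
\]
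moves the entries of $F$ by this bijection in the $i$-th coordinates of the row and the column. Since $q$ is odd, composing such maps for $i=1,\dots,r$ computes in length $O(rq^2)$ each of the linear maps defined by
\[
\alpha(F)_{x,\,x+a}=F_{x,a},\qquad \beta(F)_{x+a,\,x+2a}=F_{x,a},\qquad \gamma(F)_{x,a}=F_{x,\,x+2a}.
\]
Suppose that $B\subset\Theta$ has the property that $a+a'=2a''$ with $a,a',a''\in B$ forces $a=a'=a''$. Let $\Pi$ be the diagonal projector onto $B$. We claim that
\begin{equation}\label{had identity}
\gamma\big(\alpha(F\Pi)\,\beta(F'\Pi)\big)\,\Pi=(F\odot F')\,\Pi .
\end{equation}
Indeed, for $a''\in B$, the $(x,a'')$ entry on the left is the sum of $F_{x,a}F'_{x+a-a',\,a'}$ over $a,a'\in B$ with $a+a'=2a''$. Only $a=a'=a''$ contributes.

Represent coordinates by integers in $[0,q-1]$. For $\epsilon\in\{0,1\}^r$ and $0\leqslant\rho<rq^2$, put
\[
B_{\epsilon,\rho}=\Big\{a\in\Theta:\ \lfloor 2a_i/q\rfloor=\epsilon_i\ \text{for all } i,\ \ \sum_i a_i^2=\rho\Big\}.
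\]
For $a,a',a''$ in one of these sets we have $|a_i+a_i'-2a_i''|<q$. So $a+a'=2a''$ in $\Theta$ implies the same equality in $\Z^r$, and then $a=a'=a''$ by strict convexity of the sphere.

For fixed $\epsilon$, the projectors onto the sets $B_{\epsilon,\rho}$ are the matrices $\Pi_{r,\rho}$ given by
\[
\Pi_{0,\rho}=\delta_{0\rho}\cdot1,\qquad \Pi_{i,\rho}=\sum_{\lfloor2u/q\rfloor=\epsilon_i}\Pi_{i-1,\,\rho-u^2}\,E^{(i)}_{uu},
\]
where terms with negative second index are zero. This recursion has length $O(r^2q^3)$. The sets $B_{\epsilon,\rho}$ partition $\Theta$, so summing (\ref{had identity}) over them computes $F\odot F'$ in length $O(2^rr^2q^4)=2^{O(r)}$.
\end{proof}

\subsection{Routing}
We recall the basic property of Bene\v{s} networks \cite{Ben}.
\begin{lem}\label{benes}
Every permutation $\pi$ of $\Omega=(\Z/q)^d$ is a product of $2d-1$ permutations, which change only the coordinates $1,2,\dots,d,\dots,2,1$ respectively.
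\end{lem}
\begin{proof}
Write $\Omega=\Z/q\times\Omega'$. Form a bipartite multigraph on two copies of $\Omega'$, with one edge for each $\omega\in\Omega$, joining the images of $\omega$ and $\pi(\omega)$. It is $q$-regular, so by K\"onig's theorem it has a proper edge colouring by $\Z/q$. Now move each $\omega$ in three steps: change its first coordinate to its colour, change its $\Omega'$-coordinate to that of $\pi(\omega)$, and change its first coordinate to that of $\pi(\omega)$. Each step is a permutation. The middle one preserves the layers $\{u\}\times\Omega'$, and we apply induction to all layers at once.
\end{proof}

\subsection{Compression}
\begin{prop}\label{compress}
For every system $\Sigma$ of length $L\geqslant2$, there are a system $\Sigma'$ of length $\ell$ and an integer $m$ such that
\[
\Sol_1(\Sigma)\preceq\Sol_m(\Sigma'),\qquad m\leqslant L^{2/5}e^{O(\sqrt{\log L})},\qquad \ell\leqslant L^{1/5}e^{O(\sqrt{\log L})}.
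\]
\end{prop}
\begin{proof}
Put $k=\lceil r/2\rceil$ and $d=k+2r$, and choose the least $r\geqslant2$ with $q^{d-1}\geqslant L$. By minimality, $\log_2L=\frac52r^2+O(r)$. Hence
\begin{equation}\label{sizes}
r=O(\sqrt{\log L}),\qquad m=L^{2/5}\,2^{O(r)},\qquad K:=q^k=L^{1/5}\,2^{O(r)}.
\end{equation}
An \emph{array} is a function on $\Omega=(\Z/q)^d=(\Z/q)^k\times\Theta\times\Theta$, that is, a list of $K$ matrices. Let $T_i$ be the shift $(T_iw)(\omega)=w(\omega+\mathbf e_i)$. It either relabels the matrices, or multiplies each of them on one side by a sum of $q$ matrix units of one factor. Together with Lemma \ref{hadamard}, this shows that shifts and pointwise ring operations on arrays have programs of length $K\,2^{O(r)}$.

\smallskip\noindent\textbf{Encoding by arrays}.
Choose distinct points $\omega_1,\dots,\omega_L\in(\Z/q)^{d-1}$. Place the symbols $a,b,c,y$ of the $j$-th equation at $(0,\omega_j),\dots,(3,\omega_j)$, and place the symbol $0$ at all unused points. Let $\pi$ be a permutation of $\Omega$ which permutes cyclically the occurrences of each variable and fixes the other points. Let $\chi_0$, $\chi_1$ and $\chi$ be the indicator functions of the occurrences of $0$, of the occurrences of $1$, and of the points $(0,\omega_j)$. Then $\Sol_1(\Sigma)$ is isomorphic to the scheme of arrays $w$ satisfying
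\begin{equation}\label{array system}
w=w\circ\pi,\qquad \chi_0\,w=0,\qquad \chi_1\,w=\chi_1,\qquad \chi\cdot\big(T_1^3w-w\cdot T_1w-T_1^2w\big)=0 .
\end{equation}
If a permutation $\sigma$ changes only the $i$-th coordinate, then
\[
w\circ\sigma=\sum_{u=0}^{q-1}\chi_{\sigma,u}\,T_i^uw,
\]
where $\chi_{\sigma,u}$ is the indicator function of $\{\omega:\sigma(\omega)=\omega+u\mathbf e_i\}$. By Lemma \ref{benes}, the equations (\ref{array system}) are thus expressed by $O(dq)$ array operations involving $w$ and $O(dq)$ indicator functions.

We now replace each indicator function by an unknown array $\xi$, subject to $\xi\cdot\xi=\xi$. Since $\Z[t]/(t^2-t)=\Z\times\Z$, the locus where these unknown arrays take their intended values is open and closed. So the new array system defines a scheme $W$ which contains $\Sol_1(\Sigma)$ as an open and closed subscheme.

\smallskip\noindent\textbf{Encoding by matrices}.
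Write out the programs for this array system, and treat the $E^{(i)}_{uv}$ as variables too. Impose on them the relations
\[
E^{(i)}_{uv}E^{(i)}_{u'v'}=\delta_{vu'}E^{(i)}_{uv'},\qquad\sum_uE^{(i)}_{uu}=1,\qquad [E^{(i)}_{uv},E^{(j)}_{u'v'}]=0\quad(i\neq j).
\]
The result is a system $\Sigma'$ of length $K\,2^{O(r)}$. The displayed relations present the ring $M_m(\Z)$. Their solutions in $M_m(R)$ are therefore the $R$-algebra endomorphisms of $M_m(R)$. All of these are automorphisms, and they form $\PGL_m(R)$. Applying the inverse automorphism to every variable gives $\Sol_m(\Sigma')\cong\PGL_m\times W$. The bounds follow from (\ref{sizes}).
\end{proof}

\section{Associative and Lie algebras}
In this section, we realize matrix systems in $\Alg_n$ and $\Lie_n$. Here $m$ is any positive integer.

\subsection{Incidence schemes}
Let $\aA,\bB$ be finite sets and $\Gamma\subset\aA\times\bB$. Define $\Inc_m(\Gamma)$ to be the scheme of $m\times3m$ matrices $P_a$ $(a\in\aA)$ and $3m\times m$ matrices $Q_b$ $(b\in\bB)$ such that $P_aQ_b=0$ for all $(a,b)\in\Gamma$. We call the $P_a$ points and the $Q_b$ lines, and write each as a triple of $m\times m$ blocks.

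\begin{prop}\label{staudt}
For a system $\Sigma$ of length $\ell$, there is $\Gamma\subset\aA\times\bB$ with $|\aA|+|\bB|=O(\ell)$ and $\Sol_m(\Sigma)\preceq\Inc_m(\Gamma)$.
\end{prop}
\begin{proof}
Start with four points $F_1,\dots,F_4$ and put $D_0=F_3$, $D_1=F_4$. Add the objects in the table below, with the incidences of the second column. Here $s,t$ run over the variables, $0$ and $1$, and $j$ runs over the equations $y=ab+c$. We include $R_{s,t}$ only for the pairs $(1,t)$, $(0,c)$ and $(a,y)$, so there are $O(\ell)$ objects.
\[
\begin{array}{l|l|c|l}
\text{object}&\text{incident to}&\text{pivot block}&\text{normal form}\\ \hline
\text{line }\Lambda&F_1,\ F_2&3&(0,0,1)\\
\text{line }\Delta&F_3,\ F_4&2&(1,-1,0)\\
\text{point }D_t\ (t\neq0,1)&\Delta&3&(t,t,1)\\
\text{line }X_t&F_2,\ D_t&1&(-1,0,t)\\
\text{line }Y_t&F_1,\ D_t&2&(0,-1,t)\\
\text{point }R_{s,t}&X_s,\ Y_t&3&(s,t,1)\\
\text{line }M_t&F_3,\ R_{1,t}&2&(t,-1,0)\\
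\text{point }I_t&\Lambda,\ M_t&1&(1,t,0)\\
\text{line }N_j&I_b,\ R_{0,c}&2&(b,-1,c)
\end{array}
\]
Finally, for each $j$, require $R_{a,y}$ to be incident to $N_j$.

We normalize on an open subscheme of $\Inc_m(\Gamma)$. Require the matrix $g$ with block rows $F_1,F_2,F_3$ to be invertible, and change coordinates by $P\mapsto Pg^{-1}$, $Q\mapsto gQ$. Require the three blocks of the new $F_4$ to be invertible, and change coordinates by the block diagonal matrix they form. After multiplying $F_1,F_2,F_3$ on the left by elements of $\GL_m$, we have
\[
F_1=(1,0,0),\quad F_2=(0,1,0),\quad F_3=(0,0,1),\quad F_4=(1,1,1).
\]
Require the pivot block of every other object to be invertible. Rescale points on the left and lines on the right so that the pivot takes the value $\pm1$ shown in the table.

Going down the table, the listed incidences are now equivalent to the listed normal forms, with one free matrix $t$ for each variable. The final incidence for $j$ reads $ab-y+c=0$. All the group elements used in the normalization are uniquely determined and may be prescribed freely. Hence our open subscheme is the product of $\Sol_m(\Sigma)$ and general linear groups.
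\end{proof}

\subsection{Associative algebras}
\begin{prop}\label{realize}
Put $N=|\aA|+|\bB|$. For every $n\geqslant5m+5+4N+N^2$, there is a directed datum of rank $n$ with $\Inc_m(\Gamma)\preceq\pP$.
\end{prop}
\begin{proof}
Let $\Gamma'$ be the complement of $\Gamma$ in $\aA\times\bB$, with fibres $\Gamma'_a$ and $\Gamma'_b$. Order the set $I=\{0,1,2,3,\infty\}\sqcup\aA\sqcup\bB$ so that $0<\aA<1<2<3<\bB<\infty$. The nonzero off-diagonal summands are among
\begin{align*}
&V_{01}=\Z^m,&&V_{02}=\Z^{3m},&&V_{03}=\Z^m,\\
&V_{12}=\Z^{\aA},&&V_{23}=\Z^{\bB},&&V_{13}=\Z^{\Gamma'},\\
&V_{a1}=\Z s_a,&&V_{a2}=\Z,&&V_{a3}=\Z^{\Gamma'_a},\\
&V_{3b}=\Z t_b,&&V_{2b}=\Z,&&V_{1b}=\Z^{\Gamma'_b},
\end{align*}
together with $V_{0\infty}$. Without $V_{0\infty}$, the total rank is $5m+5+4N+3|\Gamma'|$, and $3|\Gamma'|\leqslant N^2$. We choose $V_{0\infty}$ to make the total rank $n$. The only chains giving nontrivial associativity conditions are
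\[
(0,1,2,3),\qquad(a,1,2,3),\qquad(1,2,3,b).
\]
Let $\pP^\circ\subset\pP$ be the open subscheme defined by the following conditions.
\begin{enumerate}
\item The maps $V_{12}\to\bigoplus_aV_{a2}$, $y\mapsto(s_ay)_a$, and $V_{23}\to\bigoplus_bV_{2b}$, $z\mapsto(zt_b)_b$, are isomorphisms. Let $(y_a)$ and $(z_b)$ be the preimages of the standard bases.
\item The analogous maps $V_{13}\to\bigoplus_aV_{a3}$ and $V_{13}\to\bigoplus_bV_{1b}$ are isomorphisms.
\item The products $y_az_b$ with $(a,b)\in\Gamma'$ form a basis of $V_{13}$.
\end{enumerate}
We claim that, over any ring, a point of $\pP^\circ$ satisfies
\begin{equation}\label{zero relation}
y_az_b=0\qquad\text{for }(a,b)\in\Gamma .
\end{equation}
By (2), $V_{13}=\bigoplus_aK_a$, where $K_a$ consists of the elements killed by every $s_{a'}$ with $a'\neq a$. Associativity gives $y_az_b\in K_a$ for all $(a,b)$. So the expansion of $y_az_b$ in the basis (3) involves only pairs with first entry $a$. By the same argument with the $t_b$, it involves only pairs with second entry $b$. This proves (\ref{zero relation}).

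Let $P_a\colon V_{01}\to V_{02}$ and $Q_b\colon V_{02}\to V_{03}$ be right multiplication by $y_a$ and $z_b$, acting on row vectors. By (\ref{zero relation}) they define a point of $\Inc_m(\Gamma)$. A point of $\pP^\circ$ also determines the bases
\[
(y_a),\qquad(z_b),\qquad(y_az_b)_{\Gamma'},\qquad(s_ay_az_b)_{b\in\Gamma'_a},\qquad(y_az_bt_b)_{a\in\Gamma'_b}
\]
of $V_{12}$, $V_{23}$, $V_{13}$, $V_{a3}$ and $V_{1b}$.

Conversely, choose such bases arbitrarily, together with a point of $\Inc_m(\Gamma)$. Condition (1), the names of the basis vectors and (\ref{zero relation}) determine uniquely associative products among the summands not involving the index $0$. The remaining products must be
\[
x\,y_a=xP_a,\qquad w\,z_b=wQ_b,\qquad x\,(y_az_b)=xP_aQ_b\quad\big((a,b)\in\Gamma'\big).
\]
They are associative for the chain $(0,1,2,3)$, because $P_aQ_b=0$ on $\Gamma$. Thus $\pP^\circ$ is the product of $\Inc_m(\Gamma)$ and general linear groups.
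\end{proof}

\begin{thm}\label{thm ass}
Let $\Sigma$ be a system of length $L\geqslant2$. For every $n\geqslant L^{2/5}\exp(C\sqrt{\log L})$, there is a directed datum of rank $n$ with $\Sol_1(\Sigma)\preceq\pP\preceq\Alg_n$.
\end{thm}
\begin{proof}
Propositions \ref{compress}, \ref{staudt} and \ref{realize} give
\[
\Sol_1(\Sigma)\preceq\Sol_m(\Sigma')\preceq\Inc_m(\Gamma)\preceq\pP
\]
as soon as $n$ exceeds a constant times $m+\ell^2$. This quantity is at most $L^{2/5}e^{O(\sqrt{\log L})}$. Lemma \ref{idempotents} gives $\pP\preceq\Alg_n$.
\end{proof}

\subsection{Lie algebras}
For a unital $R$-algebra $A$, let $\fsl_5(A)$ be the Lie algebra of $5\times5$ matrices with trace in $[A,A]$. The Steinberg Lie algebra $\mathfrak{st}_5(A)$ has generators $x_{ij}(a)$ for $i\neq j$, which are $R$-linear in $a$, and relations
\begin{equation}\label{steinberg}
[x_{ij}(a),x_{jk}(b)]=x_{ik}(ab)\quad(i\neq k),\qquad[x_{ij}(a),x_{kl}(b)]=0\quad(j\neq k,\ i\neq l).
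\end{equation}
Suppose $A$ is free over $R$ with a basis containing $1$. By Kassel--Loday \cite{KL}, the natural map $\mathfrak{st}_5(A)\to\fsl_5(A)$ is surjective, and its kernel is the cyclic homology group $HC_1(A)$, in the indexing of \cite{Lo}.

Let $A\in\pP(R)$. Its Hochschild homology is computed by the normalized complex relative to the separable subalgebra $\bigoplus Re_i$ \cite[Theorem 1.2.13]{Lo}. In degree $j\geqslant1$, this complex is a sum over chains $i_0\leqslant i_1<\dots<i_j<i_0$, so it vanishes. As $HC_1$ is a quotient of $HH_1$, we obtain
\begin{equation}\label{st=sl}
\mathfrak{st}_5(A)\cong\fsl_5(A).
\end{equation}
Moreover $[A,A]=V_+\otimes R$, where $V_+=\bigoplus_{i<j}V_{ij}$. When $5$ is invertible, $\fsl_5(A)$ therefore has the fixed underlying module $(\fsl_5\otimes V\oplus V_+)\otimes R$, of rank $n'\leqslant25n$. This defines a morphism $\pP\to\Lie_{n'}$ over $\Z[1/5]$.

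\begin{thm}\label{thm Lie}
There is an absolute constant $p_0$ such that, after inverting the primes $\leqslant p_0$, the morphism $\GL_{n'}\times\pP\to\Lie_{n'}$ is smooth for every directed datum. In particular, Theorem \ref{intro main}\,(2) holds.
\end{thm}
\begin{proof}
Consider the Chevalley--Eilenberg complexes of $\fsl_5(\Z)$ with coefficients in the trivial module, $\mathrm{ad}$, $\mathrm{ad}^*$ and $\mathrm{ad}\otimes\mathrm{ad}^*$. They are finite complexes of finitely generated free groups, and their $H^1$ and $H^2$ vanish over $\mathbb Q$ by Whitehead's lemmas. So these groups vanish over every field of characteristic $0$ or $>p_0$, for a suitable $p_0\geqslant5$. Enlarge $p_0$ so that the finitely many weights which are zero, a root, or a sum of two roots remain distinct in these characteristics.

Let $R\to\bar R$ be a small extension and $\bar A\in\pP(\bar R)$, and let $\fg$ be a lift of $\fsl_5(\bar A)$ to $R$. We must find a lift $A\in\pP(R)$ of $\bar A$ and an isomorphism $\fsl_5(A)\to\fg$ reducing to the identity.

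By the vanishing of $H^2$, the inclusion of $\fsl_5(\bar R)$ lifts to a homomorphism $\fsl_5(R)\to\fg$. By the vanishing of $H^1$, the resulting module structure on $\fg$ is isomorphic to $\fsl_5\otimes V_R\oplus V_{+,R}$ by a map reducing to the identity. Write $x_{ij}(a)=E_{ij}\otimes a$.

The bracket respects weights. So the second relation in (\ref{steinberg}) holds, and for distinct $i,j,k$ we have
\[
[x_{ij}(a),x_{jk}(b)]=x_{ik}(\mu_{ijk}(a,b))
\]
for a bilinear map $\mu_{ijk}$ on $V_R$. Each $E_{ij}$ acts as a derivation with cube zero, so its exponential is an automorphism. Products of these exponentials permute the indices up to signs, and the signs on the two sides agree. Hence $\mu=\mu_{ijk}$ is independent of $i,j,k$. The Jacobi identity for $x_{12}(a)$, $x_{23}(b)$, $x_{34}(c)$ says that $\mu$ is associative.

The product $\mu$ lifts that of $\bar A$. By Lemma \ref{idempotents}, after a change of basis of $V_R$ congruent to the identity, it defines a point $A\in\pP(R)$. Now (\ref{steinberg}) and (\ref{st=sl}) give a homomorphism $\fsl_5(A)\to\fg$. It reduces to the identity on generators, hence everywhere, and so it is an isomorphism.

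The last assertion follows from Theorem \ref{thm ass}, after enlarging $C$.
\end{proof}

\section{Optimality}
In this section, $X_n$ denotes either $\Alg_n$ or $\Lie_n$, with $n\geqslant2$.

\subsection{Linearizing the equations}
\begin{prop}\label{count}
The scheme $X_n\otimes\Z[1/2]$ has at most $\exp\big(O(n^{5/2}\log^2n)\big)$ irreducible components, including those which lie in positive characteristic.
\end{prop}
\begin{proof}
Let $V=\Z^n$, and let $\A^N$, with $N\leqslant n^3$, be the space of bilinear (resp.\ alternating) products $\mu$ on $V$. For $x,y,z\in V$ and $\varphi\in V^*$, let $f(x,y,z,\varphi)$ be the quadratic form in $\mu$ obtained by applying $\varphi$ to the associator (resp.\ the Jacobi expression). It is a signed sum of two or three terms of the form
\begin{equation}\label{term}
\big\langle\varphi\,\mu(-,v_3),\ \mu(v_1,v_2)\big\rangle\quad\text{or}\quad\big\langle\varphi\,\mu(v_3,-),\ \mu(v_1,v_2)\big\rangle,
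\end{equation}
where $(v_1,v_2,v_3)$ is a permutation of $(x,y,z)$. Taking standard basis vectors gives the equations $f_\nu$ $(1\leqslant\nu\leqslant n^4)$ of $X_n$.

\smallskip\noindent\textbf{Parameters}.
Let $b=(x_i,y_j,z_k,\varphi_l)\in\A^{4n^2}$ consist of four $n$-tuples. For $\alpha=(i,j,k,l)$, put $f^b_\alpha=f(x_i,y_j,z_k,\varphi_l)$, and let
\[
H=\{\alpha:ijkl\leqslant n^3\}.
\]
Each vector or covector occurring in (\ref{term}) for some $f_\alpha^b$ depends on two of the four indices. Let $\pi_b(\mu)$ be the list of coordinates of those for which the product of the two indices is at most $n^{3/2}$. There are at most $n^{3/2}(1+\log n)$ such pairs of indices. So $\pi_b$ is a linear map to $\A^{M_0}$ with $M_0=O(n^{5/2}\log n)$.

If $\alpha\in H$, then one of the two factors of each term of $f_\alpha^b$ is part of $\pi_b(\mu)$. We can therefore write
\[
f^b_\alpha(\mu)=A_\alpha\big(b,\pi_b(\mu)\big)\,\mu,
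\]
where the row vector $A_\alpha(b,c)$ is linear in $c$ and quadratic in $b$. Differentiating in $\mu$ gives
\begin{equation}\label{differential}
d_\mu f^b_\alpha(\delta)=A_\alpha\big(b,\pi_b(\mu)\big)\,\delta\qquad\text{whenever }\pi_b(\delta)=0 .
\end{equation}
For $u=(b,c)\in\A^M$, where $M=4n^2+M_0$, let $B(u)$ be the matrix whose rows are those of $\pi_b$, followed by the $A_\alpha(u)$ for $\alpha\in H$. Let $t(u)$ be the column vector $(c,0)$.

\smallskip\noindent\textbf{A linear cover}.
Introduce unknown row vectors $\lambda_\nu$, and let $Z$ be the scheme over $\Z[1/2]$ of $(u,\mu,(\lambda_\nu))$ satisfying
\begin{equation}\label{cover}
B(u)\mu=t(u),\qquad d_\mu f_\nu=\lambda_\nu B(u),\qquad\lambda_\nu t(u)=0\qquad\text{for all }\nu .
\end{equation}
The first two equations imply
\begin{equation}\label{euler}
2f_\nu(\mu)=d_\mu f_\nu(\mu)=\lambda_\nu t(u),
\end{equation}
so the projection to $\mu$ maps $Z$ to $X_n\otimes\Z[1/2]$.

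We claim that this map is surjective. Let $\mu$ be a geometric point of the target. Apply Lemma \ref{cross} to the multilinear map $(x,y,z,\varphi)\mapsto d_\mu f(x,y,z,\varphi)$. It gives $b$ such that every $d_\mu f_\nu$ lies in the span of the $d_\mu f^b_\alpha$ with $\alpha\in H$. Put $u=(b,\pi_b(\mu))$. Then $B(u)\mu=t(u)$. By (\ref{differential}), each $d_\mu f_\nu$ vanishes on $\ker B(u)$, so it equals $\lambda_\nu B(u)$ for some $\lambda_\nu$. The last equation of (\ref{cover}) follows from (\ref{euler}). It is thus enough to bound the number of components of $Z$.

\smallskip\noindent\textbf{Counting}.
For fixed $u$, the equations (\ref{cover}) form an inhomogeneous linear system in $(\mu,\lambda)$, with $n^{O(1)}$ equations and unknowns. Its coefficients are polynomials in $u$ of degree at most $3$ and of $\ell^1$-norm $n^{O(1)}$.

Let $Y_\rho\subset\A^M$ be the locus where the coefficient matrix and the augmented matrix both have rank $\rho$. It is open in the zero set of the $(\rho+1)$-minors of the augmented matrix. These minors have degree $n^{O(1)}$ and logarithmic $\ell^1$-norm $n^{O(1)}$. By Lemma \ref{bezout}, $Y_\rho$ has at most $n^{O(M)}$ components. Over each of them, with its reduced structure, $Z$ is an affine bundle, hence irreducible. Summing over the $n^{O(1)}$ values of $\rho$ shows that $Z$ has at most $n^{O(M)}=\exp(O(n^{5/2}\log^2n))$ components.
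\end{proof}

\subsection{Fat points}
A smooth morphism sends generic points of components to generic points of components, and preserves the length of the local ring there. Consequently, if the singularity type of $\Spec\C[x]/(x^e)$ appears on a complex scheme, then that scheme has a component of multiplicity $e$. Multiplicities are also unchanged by the extension $\mathbb Q\subset\C$.

\begin{thm}\label{thm optimal}
There is $c>0$ such that, for all large $L$, there is an integer $e$ with the following properties. The scheme $\Spec\Z[x]/(x^e)$ is defined by a system of length at most $L$, and the singularity type of $\Spec\C[x]/(x^e)$ appears on neither $\Alg_n\otimes\C$ nor $\Lie_n\otimes\C$ for $n\leqslant cL^{2/5}(\log L)^{-4/5}$.
\end{thm}
\begin{proof}
By repeated squaring, $x^e=0$ is expressed by a system of length at most $2\log_2e+1$. This is at most $L$ for every $e\leqslant2^{L/3}$. By Proposition \ref{count}, the total number of multiplicities occurring in dimensions at most $n$ is $\exp(O(n^{5/2}\log^2n))$. For $n=cL^{2/5}(\log L)^{-4/5}$ with $c$ small, this is less than $\lfloor2^{L/3}\rfloor$.
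\end{proof}

\subsection{Applications}\label{applications}
\begin{proof}[Proof of Corollary \ref{intro cor}]
For (1), apply Theorem \ref{intro main} to $\Spec\Z[x]/(x^e)$.

For (2), Horner's rule for the binary expansion of $p$ gives a system of length $O(\log p)$ defining $\Spec\mathbb F_p$. For $p>p_0$, Theorem \ref{intro main} gives a smooth morphism $G\times\Spec\mathbb F_p\to X_n$ with $n\leqslant(\log p)^{2/5+o(1)}$. Its image is an open subscheme on which $p=0$. The image of the identity of $G$ is therefore a non-liftable algebra over $\mathbb F_p$.

For (3), note that a non-liftable algebra in characteristic $p$ lies on a component contained in the fibre over $p$. So distinct multiplicities, and distinct odd primes, require distinct components of the schemes $X_n\otimes\Z[1/2]$. By Proposition \ref{count}, the dimensions $n\leqslant(\log x)^{2/5-\varepsilon}$ supply only $\exp(o((\log x)^{1-\varepsilon}))$ components.
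\end{proof}

\section{Appendices}

\subsection{Spanning sets for multilinear maps}
The next lemma is a multilinear form of Galligo's theorem that generic initial ideals are Borel fixed \cite{Gal}.

\begin{lem}\label{cross}
Let $\Phi\colon V_1\times\dots\times V_4\to P$ be a multilinear map over an algebraically closed field $k$, with $\dim V_s=n$ and $\dim P\leqslant N$. There are bases of the $V_s$ such that the values $\Phi_\alpha$ on basis vectors with $\alpha_1\alpha_2\alpha_3\alpha_4\leqslant N$ span the linear span of the image of $\Phi$.
\end{lem}
\begin{proof}
Order $\{1,\dots,n\}^4$ lexicographically. The variety of bases is irreducible, so we can choose bases for which the rank of $\{\Phi_\beta:\beta\leqslant\alpha\}$ is as large as possible for all $\alpha$ simultaneously. Let $D$ be the set of $\alpha$ such that $\Phi_\alpha$ is not in the span of the earlier values. The $\Phi_\alpha$ with $\alpha\in D$ form a basis of the span of the image, so $|D|\leqslant N$.

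We claim that if $\alpha\notin D$ and $\alpha_s<n$, then $\alpha+\mathbf e_s\notin D$. Put $i=\alpha_s$, and replace the basis vector $v_i$ of $V_s$ by $v_i+\epsilon v_{i+1}$. Then $\Phi_\beta$ becomes $\Phi_\beta(\epsilon)=\Phi_\beta+\epsilon\Phi_{\beta+\mathbf e_s}$ if $\beta_s=i$, and is unchanged otherwise. By maximality of the ranks,
\[
\Phi_\alpha(\epsilon)=\sum_{\beta\in D,\ \beta<\alpha}c_\beta(\epsilon)\,\Phi_\beta(\epsilon),\qquad c_\beta\in k(\epsilon).
\]
The vectors on the right are independent at $\epsilon=0$, so the $c_\beta$ are regular there. Comparing coefficients of $\epsilon$ expresses $\Phi_{\alpha+\mathbf e_s}$ in terms of vectors $\Phi_\beta$ and $\Phi_{\beta+\mathbf e_s}$ with $\beta<\alpha$. All these indices precede $\alpha+\mathbf e_s$, which proves the claim.

Hence, if $\alpha\in D$, then $D$ contains every index which is coordinatewise at most $\alpha$. So $\alpha_1\alpha_2\alpha_3\alpha_4\leqslant|D|\leqslant N$.
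\end{proof}

\subsection{A B\'ezout inequality over the integers}
For an integral closed subscheme $Y\subset\mathbb P^M_\Z$, let $\deg Y$ be the degree of $Y_{\mathbb Q}$, taken to be zero if $Y_{\mathbb Q}$ is empty. Let $\hgt Y$ be the Faltings height for the Fubini--Study metric. We use the following facts from \cite[\S\S3.1--3.3]{BGS}.
\begin{enumerate}
\item $\hgt Y\geqslant0$, and $\hgt Y\geqslant\log p$ if $Y$ lies over the prime $p$.
\item $\hgt\mathbb P^M_\Z\leqslant M^2$.
\item Suppose $\dim Y\geqslant1$. If a form $f$ of degree $D$ and $\ell^1$-norm at most $e^h$ does not vanish on $Y$, then $\hgt(\mathrm{div}f|_Y)\leqslant D\hgt Y+h\deg Y$.
\end{enumerate}
The argument below is the usual one over a field \cite{He}, with heights added.

\begin{lem}\label{bezout}
Let $D,h\geqslant1$. The zero set in $\A^M_\Z$ of any family of polynomials of degree at most $D$ and $\ell^1$-norm at most $e^h$ has at most $2(h+M^2)(2D)^{M+1}$ irreducible components.
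\end{lem}
\begin{proof}
Homogenize all the polynomials to degree $D$. It suffices to bound the number of components of their zero set $W\subset\mathbb P^M_\Z$. Put $w(Y)=\hgt Y+h\deg Y$, so that $w(Y)\geqslant\log2$ by (1).

Start with the collection $\{\mathbb P^M_\Z\}$. At each stage, keep every member which is contained in $W$ or is a closed point. Replace every other member $Y$ by the components of $\mathrm{div}f|_Y$, for some $f$ in the family not vanishing on $Y$. By (3) and the inequality $\deg(\mathrm{div}f|_Y)\leqslant D\deg Y$, each stage multiplies the total weight by at most $2D$.

The union of the members always contains $W$. After $M+1$ stages, every member is contained in $W$ or is a closed point, so every component of $W$ is a member. By (2), the total weight is then at most $(h+M^2)(2D)^{M+1}$.
\end{proof}

\end{document}
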